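\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rk}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[The cohomology of irreducible Harish-Chandra modules]
{The relative Lie algebra cohomology of irreducible Harish-Chandra modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$(\mathfrak g,K)$-cohomology, Kazhdan--Lusztig--Vogan polynomials,
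Soergel bimodules, Markov traces}
\subjclass[2020]{22E41, 22E47, 20C08, 14M27}

\begin{document}

\begin{abstract}
The $(\g,K)$-cohomology of the irreducible unitary representations of a
semisimple Lie group was computed by Vogan and Zuckerman in 1984. Much less
has been known for irreducible representations that are not unitary. We show
that such a representation has non-zero cohomology with coefficients in the
dual of an irreducible finite dimensional module $F$ exactly when it belongs
to the block of $F$. We then express the dimension of every cohomology group
in terms of Kazhdan--Lusztig--Vogan polynomials, for all connected semisimple
groups with finite center whose Lie algebra has no factor
$\mathfrak{sl}_{2n+1}(\R)$. For complex groups the answer is the Markov trace
of a Kazhdan--Lusztig basis element.
\end{abstract}

\maketitle

\section{Introduction}

Relative Lie algebra cohomology (see~\cite{BW}) is the link between the
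representations of a semisimple Lie group and the topology of its locally
symmetric spaces. The basic local problem is to compute
$H^n(\g,K;X\otimes F^*)=\Ext^n_{(\g,K)}(F,X)$, where $X$ is an irreducible
Harish-Chandra module and $F$ is irreducible and finite dimensional. Only
unitary $X$ contribute to the cohomology of compact quotients. Non-unitary
ones occur among the constituents of the induced modules that describe
Eisenstein cohomology~\cite{Franke}.

For unitary $X$ with the infinitesimal character of $F$, the differential of
the standard complex is zero, and the problem becomes one about $K$-types. It
was solved by Enright for complex groups~\cite{Enright}, by Speh for
$GL_n(\R)$~\cite{Speh} and, building on work of Parthasarathy and Kumaresan, by
Vogan and Zuckerman in general~\cite{VZ}.

Without unitarity the differential need not vanish. Borel and Wallach computed
the cohomology of the relevant induced modules and proved vanishing theorems
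for their Langlands quotients~\cite{BW}. Groups of real rank one are treated
in~\cite[Chapter~VI]{BW} and~\cite{Collingwood}. The Kazhdan--Lusztig--Vogan
polynomials~\cite{LV,Vogan3} determine the $\Ext$-groups between standard and
irreducible modules, and $\Ext^1$ between distinct irreducible modules. More
recently, Bezrukavnikov and Vilonen~\cite{BV} and Larson and Romanov~\cite{LR}
described morphisms between the corresponding equivariant sheaves on the flag
variety by analogues of Soergel bimodules. These morphism spaces are usually
infinite dimensional in total and differ from the $\Ext$-groups of
$(\g,K)$-modules. We know of no earlier formula for the cohomology of a general
irreducible module, even for $SL_n(\C)$.

In this paper we first determine, for every connected semisimple group with
finite center, which $X$ have non-zero cohomology. They are precisely the
modules in the block of $F$. This follows quickly from~\cite{BV,LR} once the
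cohomology has been identified with a $\Tor$-group. Our main result,
Theorem~\ref{t:main}, gives the dimension of the cohomology in every degree in
terms of the Kazhdan--Lusztig--Vogan polynomials $P_{Q,\gamma}$, where $\gamma$
is the parameter of $X$. In particular, the total dimension is
\[2^{\rk\g-\rk K}\sum_{Q}P_{Q,\gamma}(1),\]
where $Q$ runs over the closed $K$-orbits on the flag variety. These formulas
hold for all simple real Lie algebras, and their sums, apart from the single
family $\mathfrak{sl}_{2n+1}(\R)$. The displayed formula is false for
$\mathfrak{sl}_3(\R)$, and for this family we obtain only the non-vanishing
criterion and the description by $\Tor$-groups.

The proof reads off the cohomology from the minimal free resolution of a
graded module over the polynomial functions on a Cartan subalgebra. The
essential step is to show that all the differentials of this resolution vanish
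on a Cartan subalgebra of $\mathfrak k$. For complex groups this is the
freeness of the Hochschild homology of Soergel bimodules, due to Rasmussen in
type $A$~\cite{Rasmussen} and to Webster and Williamson in general~\cite{WW}.
For the trivial representation it is the equivariant formality of the isotropy
action on a compact symmetric space~\cite{Goertsches}. We borrow from~\cite{WW}
the device of averaging over a reductive group. To use it for real groups, we
transfer the problem to an inner form with just one conjugacy class of Cartan
subalgebras, and we replace the theory of character sheaves by a
Bia{\l}ynicki-Birula decomposition.

Section~2 recalls the geometry of Harish-Chandra modules, expresses their
cohomology through Betti numbers and sets up the transfer. Section~3 proves the
theorem on minimal resolutions and then computes the Betti numbers.

Our references are~\cite{BW,Green} for Harish-Chandra modules, \cite{RS} for
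orbits on flag varieties and~\cite{BL} for equivariant sheaves. Cohomology has
complex coefficients and functors on complexes of sheaves are derived. We halve
the degrees of modules concentrated in even cohomological degrees, and we write
$M\langle j\rangle$ for $M$ with all its degrees raised by $j$. Hilbert series
and graded ranks are written in the variable $q$.

\section{Harish-Chandra modules and the flag variety}

\subsection{Reduction to trivial coefficients}\label{s:reduction}
Let $G_\R$ be a connected semisimple Lie group with finite center. Let $\g$ be
its complexified Lie algebra and $K$ the complexification of a maximal compact
subgroup. A \emph{block} is a class of irreducible $(\g,K)$-modules for the
equivalence relation generated by the non-vanishing of $\Ext^1$. The
\emph{principal block} is that of the trivial module.

By Wigner's lemma, $\Ext^*_{(\g,K)}(F,X)=0$ unless $X$ and $F$ have the same
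infinitesimal and central characters. Both characters are constant on blocks.
Translation from the infinitesimal character of $F$ to the trivial one is an
equivalence that preserves $\Ext$-groups and takes $F$ to $\C$;
see~\cite{BW,Green}. We may therefore assume that $F=\C$, that $X$ has trivial
infinitesimal character and that $G_\R$ has trivial center.

From now on, then, $G$ is a complex adjoint semisimple group with an involution
$\theta$, and $K$ is the identity component of $G^\theta$. Fix a
$\theta$-stable Borel subgroup $B$ and a $\theta$-stable maximal torus
$T\subseteq B$, with Lie algebra $\ft$ and Weyl group $W$. Then $B_K=B\cap K$
is a Borel subgroup of $K$ and $T_K=T\cap K$ is a maximal torus of $K$. The
restriction $\sigma$ of $\theta$ to $\ft$ is an automorphism of the Dynkin
diagram. Put
\[r=\dim\ft^\sigma=\rk K,\qquad \ell=\dim\ft-r.\]

\subsection{The Lusztig--Vogan module}
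Let $\cB=G/B$ and let $Q$ be a $K$-orbit on $\cB$, of dimension $d_Q$. A Borel
subgroup belonging to $Q$ contains a $\theta$-stable maximal torus, and it
identifies that torus with $T$. In this way $Q$ determines an involution
$\theta_Q\in W\sigma$ of $\ft$. Let $\ft_Q$ be its fixed space. Then
$\dim\ft_Q\leq r$, and $\ft_Q$ determines $\theta_Q$ because $\theta_Q$ is
orthogonal. The orbit $Q$ is closed if and only if $\theta_Q=\sigma$. The
stabilizer in $K$ of a point of $Q$ is an extension of a diagonalizable group
with Lie algebra $\ft_Q$ by a unipotent group. Its component group has exponent
at most $2$.

A \emph{parameter} $\gamma$ is an orbit together with an irreducible
$K$-equivariant local system on it. We identify an orbit with the parameter
given by its trivial local system. Write $d_\gamma$ and $c_\gamma$ for the
dimension and codimension of the orbit. Let $\IC_\gamma$ be the intersection
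complex, normalized so that the local system is in degree $0$. By
localization~\cite{BB}, the parameters index the irreducible $(\g,K)$-modules
$X_\gamma$ with trivial infinitesimal character.

We use the following facts from~\cite{LV}; see also~\cite{LR}. The odd
cohomology sheaves of $\IC_\gamma$ vanish. The coefficient of $q^j$ in the
\emph{Kazhdan--Lusztig--Vogan polynomial} $P_{\delta,\gamma}$ is the
multiplicity of $\delta$ in the cohomology sheaf of degree $2j$. Let $\cH$ be
the Hecke algebra of $W$ over $\mathbb Z[q^{\pm1}]$, with $(T_s+1)(T_s-q)=0$.
The free $\mathbb Z[q^{\pm1}]$-module $\cM$ on the parameters is a right
$\cH$-module, with an explicit action, and the elements
$C_\gamma=\sum_\delta P_{\delta,\gamma}\,\delta$ form a basis.

Call a complex \emph{even} if it is a finite direct sum of complexes
$\IC_\gamma[-2j]$, and give $\IC_\gamma[-2j]$ the class $q^jC_\gamma\in\cM$.
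For a simple reflection $s$, let $P_s$ be the corresponding minimal parabolic
subgroup and $\pi_s\colon\cB\to G/P_s$ the projection. The functor
$\Theta_s=\pi_s^*\pi_{s*}$ preserves even complexes and multiplies their
classes by $T_s+1$. A \emph{Bott--Samelson complex} is a complex
$\Theta_{s_k}\cdots\Theta_{s_1}\C_Q$ with $Q$ a closed orbit.

\subsection{Equivariant cohomology}
Let $S=\C[\ft]$, let $J\subseteq S$ be the ideal of $\ft^\sigma$ and put
$\bar S=S/J$. For an even complex $\cF$, set $M(\cF)=H_K^*(\cB,\cF)$. This is a
graded module over $H_G^*(\cB)=S$. We write $M_\gamma=M(\IC_\gamma)$. For $Q$
closed we have
\begin{equation}\label{e:BS}
M(\C_Q)=\bar S,\qquad M(\Theta_s\cF)\cong M(\cF)\otimes_{S^s}S,
\end{equation}
the second isomorphism being the Leray--Hirsch theorem. The next theorem
is~\cite[Theorem~3.2 and Proposition~3.6]{BV}; it is also proved in~\cite{LR}.

\begin{theorem}[Bezrukavnikov--Vilonen, Larson--Romanov]\label{t:BV}
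Let $X_\gamma$ and $X_\delta$ belong to the principal block.
\begin{enumerate}[(i)]
\item A shift of $\IC_\gamma$ is a direct summand of a Bott--Samelson complex.
\item Equivariant cohomology induces an isomorphism of graded spaces
\[\bigoplus_j\Hom_{D^b_K(\cB)}(\IC_\gamma,\IC_\delta[j])\cong
\Hom_{H_K^*(\pt)\otimes S}(M_\gamma,M_\delta).\]
\end{enumerate}
\end{theorem}

We also need the usual filtration by orbits. Put
$P^!_{Q,\gamma}=q^{d_\gamma-d_Q}P_{Q,\gamma}(q^{-1})$.

\begin{lemma}\label{l:filtration}
Order the orbits so that the union of each initial segment is closed. Then
$M_\gamma$ has an increasing filtration indexed by the orbits, whose
subquotient at $Q$ is a free $\C[\ft_Q]$-module of graded rank
$P^!_{Q,\gamma}$. If $U$ is the union of a final segment, then
$H_K^*(U,\IC_\gamma)$ is the corresponding quotient of $M_\gamma$.
\end{lemma}
\begin{proof}
By the description of the stabilizers, $H_K^*(Q)=\C[\ft_Q]$, a non-trivial
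irreducible equivariant local system on $Q$ has no equivariant cohomology, and
all equivariant local systems are self-dual. Let $i$ be the inclusion of $Q$.
By Verdier duality, $i^!\IC_\gamma$ has no odd cohomology sheaves, and the
multiplicities of the trivial local system in the even ones are the
coefficients of $P^!_{Q,\gamma}$. So $H_K^*(Q,i^!\IC_\gamma)$ is free of the
stated rank and lies in even cohomological degrees. The long exact sequences
obtained by removing one orbit at a time therefore break into short exact
sequences.
\end{proof}

\subsection{Cohomology and Betti numbers}
Let $Z=K\backslash G$, an affine variety on which $G$ acts from the right. A
$K$-equivariant complex on $\cB$ determines a $B$-equivariant complex on $Z$,
for which we use the same letter. Thus $M(\cF)=H_T^*(Z,\cF)$. The following is
a form of derived localization (compare~\cite{BL2}). We include a direct proof.

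\begin{proposition}\label{p:compare}
For all $n$, we have
$H^n(\g,K;X_\gamma)\cong H^{n-c_\gamma}(Z,\IC_\gamma)$.
\end{proposition}
\begin{proof}
Let $\mathcal X$ be the $D$-module on $\cB$ with global sections $X_\gamma$,
and let $N$ be the space of global sections of its pullback to $G$. Left
translation makes $N$ a $(\g,K)$-module, and right translation gives a
commuting rational action of $B$. As $G$ is affine,
$H^p(B,N)=H^p(\cB,\mathcal X)$. By~\cite{BB}, this is $X_\gamma$ for $p=0$ and
zero for $p>0$.

Consider the complex of rational $B$-modules
$\Omega^\bullet=\Hom_K(\Lambda^\bullet(\g/\mathfrak k),N)$. Since $K$ is
reductive, its terms are $B$-acyclic, and its $B$-invariants form the standard
complex of $X_\gamma$. Its $B$-hypercohomology is therefore
$H^*(\g,K;X_\gamma)$.

On the other hand, $\Omega^\bullet$ is the global de Rham complex of the
$B$-equivariant $D$-module on $Z$ defined by $\mathcal X$. By Cartan's homotopy
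formula, $B$ acts trivially on its cohomology. Since $H^p(B,\C)=0$ for $p>0$,
the $B$-hypercohomology equals the de Rham cohomology. The Riemann--Hilbert
correspondence identifies the latter, in degree $n$, with the hypercohomology
in degree $n-\dim Z$ of the perverse sheaf $\IC_\gamma[\dim Z-c_\gamma]$.
\end{proof}

For a finitely generated graded $S$-module $M$, put
\[\tau(M)=\sum_{i,j}\dim\Tor_i^S(M,\C)_j\,a^iq^j.\]
This polynomial records the terms of the minimal free resolution of $M$.

Let $Z_Q\subseteq Z$ be the closed $B$-orbit corresponding to a closed orbit
$Q$. On $Z$, the complex $\Theta_{s_k}\cdots\Theta_{s_1}\C_Q$ is the direct
image of the constant sheaf under the projective morphism
\begin{equation}\label{e:Y}
Y=Z_Q\times^BP_{s_1}\times^B\cdots\times^BP_{s_k}\longrightarrow Z.
\end{equation}

\begin{proposition}\label{p:tor}
If $\cF$ is even, then the Poincar\'e polynomial of $H^*(Z,\cF)$ is obtained
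from $\tau(M(\cF))$ by setting $q=t^2$ and $a=t^{-1}$. In particular,
\[\sum_n\dim H^n(\g,K;X_\gamma)\,t^n
=t^{c_\gamma}\,\tau(M_\gamma)\big|_{q=t^2,\ a=t^{-1}}.\]
\end{proposition}
\begin{proof}
There is an Eilenberg--Moore spectral sequence
$\Tor^S(M(\cF),\C)\Rightarrow H^*(Z,\cF)$, in which $\Tor_i^S(M(\cF),\C)_j$ has
total degree $2j-i$. It is additive in $\cF$, and we must show that it
degenerates for $\cF=\IC_\gamma$. We may assume $M_\gamma\neq0$.

Lemma~\ref{l:filtration} then gives an orbit $Q$ with $P_{Q,\gamma}\neq0$. So
the standard module with parameter $Q$ occurs in the character formula of
$X_\gamma$. It also occurs in that of the trivial module, which corresponds to
the constant sheaf. All composition factors of a standard module lie in one
block, so $X_\gamma$ belongs to the principal block.

By Theorem~\ref{t:BV}(i), it now suffices to treat Bott--Samelson complexes,
that is, the spectral sequence $\Tor^S(H_T^*(Y),\C)\Rightarrow H^*(Y)$ with $Y$
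as in~\eqref{e:Y}. Here $H_T^*(Y)$ is the $K$-equivariant cohomology of an
iterated $\mathbb P^1$-bundle over a closed orbit, so it is pure. Franz and
Weber~\cite{FW} proved that this spectral sequence degenerates whenever the
equivariant cohomology is pure. Indeed, the differentials preserve the weight
$2j$ and raise $2j-i$ by one, whereas they lower $i$ by at least two.
\end{proof}

\begin{corollary}\label{c:block}
Let $G_\R$ be any connected semisimple Lie group with finite center, $X$ an
irreducible Harish-Chandra module and $F$ an irreducible finite dimensional
representation. Then $H^*(\g,K;X\otimes F^*)\neq0$ if and only if $X$ belongs
to the block of $F$.
\end{corollary}
\begin{proof}
By Section~\ref{s:reduction} we may take $F=\C$ and $X=X_\gamma$. By
Proposition~\ref{p:tor} and Nakayama's lemma, the cohomology is non-zero
exactly when $M_\gamma\neq0$. We have just seen that this puts $X_\gamma$ in
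the principal block. The converse is Theorem~\ref{t:BV}(ii) with
$\delta=\gamma$.
\end{proof}

\subsection{Pairs of minimal rank}\label{s:minrank}
Except in the closing remarks, we assume from here on the following condition.
\begin{equation}\label{e:star}
\text{The Lie algebra of $G_\R$ has no factor $\mathfrak{sl}_{2n+1}(\R)$,
$n\geq1$.}
\end{equation}
Equivalently, $\sigma$ does not restrict to the flip of a component of type
$A_{2n}$.

Let $\theta_0$ be the automorphism of $G$ that induces $\sigma$ and preserves a
pinning of $(B,T)$. Let $K_0$ be the identity component of $G^{\theta_0}$. Up
to isogeny, $(G,K_0)$ is a product of pairs from the list
\[(H,H),\quad(H\times H,H),\quad(SL_{2n},Sp_{2n}),\quad(SO_{2n},SO_{2n-1}),
\quad(E_6,F_4).\]
These are the symmetric pairs of minimal rank. We use the following standard
properties; see~\cite{RS,Ressayre} for those concerning orbits.

The root spaces of the $\sigma$-fixed roots lie in the Lie algebra of $K_0$,
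and the restriction $H_G^*(\pt)\to H_{K_0}^*(\pt)$ is surjective. All
stabilizers of $K_0$ on $\cB$ are connected. Sending an orbit to its involution
of $\ft$ is a bijection from the $K_0$-orbits onto
\[I=\{w^{-1}\sigma w\mid w\in W\}.\]
For $z\in I$, let $l(z)$ be the least length of a $w$ with $z=w^{-1}\sigma w$.
This is the dimension of the orbit $Q_z$ minus that of the closed orbit
$Q_\sigma$. Unless $Q_z$ is open, there is a simple reflection $s$ with
$l(szs)>l(z)$. The Lusztig--Vogan module $\cM_0$ of $(G,K_0)$ has basis $m_z$,
$z\in I$, with
\begin{equation}\label{e:action}
m_zT_s=\begin{cases}
m_{szs}, & \text{if } l(szs)>l(z),\\
q\,m_z, & \text{if } szs=z,\\
q\,m_{szs}+(q-1)m_z, & \text{if } l(szs)<l(z).
\end{cases}
\end{equation}
We write $C_z$, $P_{y,z}$, $P^!_{y,z}$ and $M_z$ for the objects attached to
this pair.

\begin{proposition}\label{p:transfer}
For every even complex $\cF$ for $(G,K)$, the $S$-module $M(\cF)$ is a direct
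sum of shifts of the $M_z$, with unique multiplicities. Hence there is a
homomorphism of $\cH$-modules $\phi\colon\cM\to\cM_0$ such that the coefficient
of $q^jC_z$ in $\phi(C_\gamma)$ is the multiplicity of $M_z\langle j\rangle$ in
$M_\gamma$.
\end{proposition}
\begin{proof}
Each $M_z$ is non-zero by Lemma~\ref{l:filtration}, so every parameter of
$(G,K_0)$ lies in the principal block. As $H_G^*(\pt)=S^W$ surjects onto
$H^*_{K_0}(\pt)$, an $S$-linear map between the $M_z$ is also
$H^*_{K_0}(\pt)$-linear. By Theorem~\ref{t:BV}(ii), the graded $S$-modules
$M_z\langle j\rangle$ are therefore indecomposable and pairwise non-isomorphic.

By~\eqref{e:BS}, the module of a Bott--Samelson complex depends only on
$\sigma$ and the sequence of reflections. It is thus the same for the two
pairs, and so it is a direct sum of shifts of the $M_z$. Every non-zero
$M_\gamma$ is, up to shift, a summand of such a module. The first assertion now
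follows from the Krull--Schmidt theorem. The map $\phi$ commutes with $T_s+1$
because, for both pairs, this operator corresponds to $-\otimes_{S^s}S$.
\end{proof}

\section{The cohomology of an irreducible module}

Define a $\mathbb Z[q^{\pm1}]$-linear map
$\tau\colon\cM_0\to\mathbb Z[q^{\pm1},a]$ by $\tau(C_z)=\tau(M_z)$. Then
\begin{equation}\label{e:tauphi}
\tau(M_\gamma)=\tau(\phi(C_\gamma)).
\end{equation}
By Proposition~\ref{p:tor}, what remains is to compute $\tau$ and $\phi$. We
begin with the shape of the minimal resolutions.

\subsection{Minimal free resolutions}

\begin{proposition}\label{p:free}
Suppose that $\theta=\theta_0$. Let $Y'$ be a smooth variety with a right
action of $K$, and let $f\colon Y'\to Z$ be an equivariant projective morphism.
Then $H_K^*(Y')$ is a free $H_K^*(\pt)$-module.
\end{proposition}
\begin{proof}
Let $Z^+=K\backslash KB$ be the closed $B$-orbit in $Z$, and consider the
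projective morphism
\[p\colon Z^+\times^{B_K}K\longrightarrow Z.\]
We claim that $p$ is surjective. The roots vanishing on $\ft^{-\sigma}$ are the
$\sigma$-fixed ones, and their root spaces lie in $\mathfrak k$. Hence
$\ft^{-\sigma}$ is its own centralizer in $\g^{-\theta}$, so $T$ contains a
maximal $\theta$-split torus. It follows that $KTK$ is dense in
$G$~\cite{Richardson}. The image of $p$ is thus dense and closed, which proves
the claim.

By the decomposition theorem, $\C_Z$ is a direct summand of $p_!\C$ in the
$K$-equivariant derived category. Therefore $H_K^*(Y')=\Hom^*(\C_Z,f_*\C)$ is a
direct summand of $\Hom^*(\C,p^!f_*\C)$. Factor $p$ as a closed embedding into
$Z\times^{B_K}K$ followed by a smooth map. Base change then identifies
$\Hom^*(\C,p^!f_*\C)$, up to a shift, with the cohomology with supports
$H^*_{T_K,E}(Y')$, where $E=f^{-1}(Z^+)$. Since $H^*_{T_K}(\pt)=\bar S$ is free
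over $H^*_K(\pt)$, it is enough to show that $H^*_{T_K,E}(Y')$ is free over
$\bar S$.

Choose a cocharacter $\lambda$ of $T_K$ that is strictly dominant for $B$ and
has the same fixed points on $Y'$ as $T_K$. Then $A=K\backslash KT$ is a
component of the fixed locus of $\lambda$ on $Z$. As $u\to\infty$, the action
of $\lambda(u)$ contracts $Z^+$ onto $A$. The full attracting set of $A$ is
irreducible, and the weights on $\g/\mathfrak k$ show that its dimension is
$\dim B-\dim B_K=\dim Z^+$. Since $Z^+$ is closed, it is the whole attracting
set.

As $f$ is proper, $E$ is the union of the attracting sets $E_1,\dots,E_m$ of
those components $F_1,\dots,F_m$ of the fixed locus in $Y'$ that lie over $A$.
Each $E_i$ is smooth and is an affine space bundle over
$F_i$~\cite{Bialynicki}. Using an equivariant embedding of $Y'$ in a projective
space, we may order the $E_i$ so that each $E_1\cup\dots\cup E_i$ is closed.

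We conclude by the argument of Atiyah and Bott~\cite{AB}. By the Thom
isomorphism, $H^*_{T_K,E_1}(Y')$ is a shift of the free module
$H^*(F_1)\otimes\bar S$. Its natural map to $H^*_{T_K}(F_1)$ is multiplication
by the Euler class of the normal bundle of $E_1$. The weights of $T_K$ on this
bundle along $F_1$ are non-zero, so the map is injective. As it factors through
$H^*_{T_K,E}(Y')$, the sequence
\[0\to H^*_{T_K,E_1}(Y')\to H^*_{T_K,E}(Y')\to
H^*_{T_K,E\setminus E_1}(Y'\setminus E_1)\to0\]
is exact. Repeating the argument with $E_2,\dots,E_m$ shows that
$H^*_{T_K,E}(Y')$ is free.
\end{proof}

We now return to an arbitrary pair $(G,K)$ satisfying~\eqref{e:star}.

\begin{theorem}\label{t:minimal}
Let $M=M(\cF)$ with $\cF$ even. Then the differentials of the minimal free
resolution of $M$ have all their entries in $J$. Consequently
$\Tor_i^S(M,\bar S)\cong\Tor_i^S(M,\C)\otimes\bar S$ for all $i$.
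\end{theorem}
\begin{proof}
The assertion passes to direct sums and summands, so we may assume that $\cF$
is a Bott--Samelson complex. By~\eqref{e:BS} we may then assume that
$\theta=\theta_0$. Let $Y$ be as in~\eqref{e:Y}, so that $M=H_T^*(Y)$.

Apply Proposition~\ref{p:free} to $Y'=Y\times^{B_K}K$. It shows that
$H^*_{T_K}(Y)=H_K^*(Y')$ is free over $H_K^*(\pt)$. This module is therefore
maximal Cohen--Macaulay over the polynomial ring $\bar S$, and hence free over
it. Its rank is thus $\dim H^*(Y)$. Now use Proposition~\ref{p:tor} and the
spectral sequence $\Tor^S(M,\bar S)\Rightarrow H^*_{T_K}(Y)$ to get
\[\dim\Tor^S(M,\C)=\dim H^*(Y)=\rk_{\bar S}H^*_{T_K}(Y)
\leq\rk_{\bar S}\Tor^S(M,\bar S).\]
Let $L_\bullet$ be the minimal free resolution of $M$. The left side is the
total rank of the complex of free modules $L_\bullet\otimes_S\bar S$, and the
right side is the total rank of its homology. Hence the differential of this
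complex is zero.
\end{proof}

\begin{corollary}\label{c:total}
Under~\eqref{e:star}, every parameter $\gamma$ satisfies
\[\dim H^*(\g,K;X_\gamma)=2^\ell\sum_{Q\ \mathrm{closed}}P_{Q,\gamma}(1).\]
\end{corollary}
\begin{proof}
The localization of $\C[\ft_Q]$ at $J$ is zero unless $Q$ is closed. By
Lemma~\ref{l:filtration}, $(M_\gamma)_J$ has length
$e=\sum_{Q\ \mathrm{closed}}P_{Q,\gamma}(1)$. The pair $(G,K_0)$ has only one
closed orbit, so the same lemma shows that $J$ annihilates each $(M_z)_J$. By
Proposition~\ref{p:transfer}, it annihilates $(M_\gamma)_J$. The Koszul complex
on the $\ell$ linear generators of $J$ now shows that
$\Tor_i^S(M_\gamma,\bar S)$ has rank $\binom{\ell}{i}e$. Apply
Theorem~\ref{t:minimal} and Proposition~\ref{p:tor}.
\end{proof}

\subsection{The graded Betti numbers}
If $(G,K_0)$ is a product, then $\cM_0$ is the tensor product of the modules of
the factors, and $\tau$ is multiplicative by the K\"unneth formula. So it
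suffices to compute $\tau$ for the five kinds of pairs in
Section~\ref{s:minrank}. The pairs $(H,H)$, $(SO_{2n},SO_{2n-1})$ and
$(E_6,F_4)$ have $\ell=0$, $1$ and $2$, respectively. They are covered by the
next proposition.

\begin{proposition}\label{p:small}
We have $\tau(C_z)=\sum_{i=0}^{\ell}\tau_i\,a^i$, where
\[\tau_0=P_{\sigma,z},\qquad \tau_\ell=q^\ell P^!_{\sigma,z},\qquad
\sum_{i=0}^\ell(-1)^i\tau_i=(1-q)^\ell\sum_{y\in I}P^!_{y,z}.\]
These equations determine $\tau$ when $\ell\leq2$.
\end{proposition}
\begin{proof}
By Theorem~\ref{t:minimal}, $\tau_i$ is the graded rank of the free
$\bar S$-module $\Tor_i^S(M_z,\bar S)$, which vanishes for $i>\ell$.

The $\bar S$-dual of $M_z/JM_z$ is $\Hom_S(M_z,M_\sigma)$. By
Theorem~\ref{t:BV}(ii), this is $\Hom^*(\IC_z,\C_{Q_\sigma})$, which has graded
rank $P_{\sigma,z}(q^{-1})$. This gives $\tau_0$.

The Koszul complex gives
$\Tor^S_\ell(M_z,\bar S)=\Hom_S(\bar S,M_z)\langle\ell\rangle$. For
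$y\neq\sigma$, no non-zero element of $\C[\ft^y]$ is annihilated by $J$. So
$\Hom_S(\bar S,M_z)$ is the first step of the filtration in
Lemma~\ref{l:filtration}. This gives $\tau_\ell$.

Finally, $\sum(-1)^i\tau_i$ is $(1-q)^{r+\ell}$ times the Hilbert series of
$M_z$. By Lemma~\ref{l:filtration}, that series is
$(1-q)^{-r}\sum_yP^!_{y,z}$.
\end{proof}

Next consider $(SL_{2n},Sp_{2n})$, and write $\tau^{(n)}$ for $\tau$. Let
$\cH'$ be the subalgebra generated by $T_2,\dots,T_{2n-2}$, which we identify
with the Hecke algebra of $SL_{2n-2}$. The following rules are analogous to
those for the Jones--Ocneanu trace~\cite{Jones}, and the proof is modelled on
the categorified Markov move; see~\cite{Rasmussen}.

\begin{proposition}\label{p:markov}
We have $\tau^{(1)}(m_\sigma)=1$. For $n\geq2$ and $h\in\cH'$,
\begin{align*}
\tau^{(n)}(m_\sigma h)&=(1+aq)\,\tau^{(n-1)}(m_\sigma h),\\
\tau^{(n)}(m_\sigma T_1h)&=aq(q-1)\,\tau^{(n-1)}(m_\sigma h).
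\end{align*}
Every $m_z$ is of the form $m_\sigma h$ or $m_\sigma T_1h$, so these rules
determine $\tau^{(n)}$.
\end{proposition}
\begin{proof}
For $n=1$ we have $\bar S=S$. Let $n\geq2$, $N=2n$ and $R=\C[x_1,\dots,x_N]$,
so that $S=R/(x_1+\dots+x_N)$. Computing Betti numbers over $R$ instead of $S$
multiplies $\tau$ by $1+aq$ for every $n$, so we may work over $R$. We have
\[\bar S=R/(x_i+x_{N+1-i}\mid1\leq i\leq n).\]
The map $R^{s_1}\to\bar S$ is surjective, and its kernel is generated by
\[x_1+x_2+x_{N-1}+x_N,\qquad x_1x_2-x_{N-1}x_N,\qquad
x_i+x_{N+1-i}\quad(3\leq i\leq n).\]
Thus $\bar S\otimes_{R^{s_1}}R$ is the quotient of $R$ by this regular
sequence. Modulo the first element, the second equals $(x_1+x_N)(x_2+x_N)$, and
we use that product in its place.

Put $R'=R/(x_1,x_N)$, and let $\bar S'$ be the analogue of $\bar S$ over $R'$.
Set $x_1=x_N=0$ in the Koszul resolutions of $\bar S$ and
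$\bar S\otimes_{R^{s_1}}R$. In each case one equation becomes zero and the
others become the equations of $\bar S'$. Hence
\[\bar S\otimes^L_RR'\simeq\bar S'\oplus\bar S'\langle1\rangle[1],\qquad
(\bar S\otimes_{R^{s_1}}R)\otimes^L_RR'\simeq
\bar S'\oplus\bar S'\langle2\rangle[1].\]
The functor $-\otimes^L_RR'$ does not change $\Tor$ with $\C$. For
$2\leq i\leq N-2$, it intertwines $-\otimes_{R^{s_i}}R$ with the corresponding
functor for $R'$. So if $h$ is a product of elements $T_i+1$ of $\cH'$, then
$\tau^{(n)}(m_\sigma h)$ and $\tau^{(n)}(m_\sigma(T_1+1)h)$ are obtained from
$\tau^{(n-1)}(m_\sigma h)$ by multiplying by $1+aq$ and $1+aq^2$, respectively.
Such products span $\cH'$, and the two rules follow.

The set $I$ can be identified with the perfect matchings of $\{1,\dots,N\}$,
where $\sigma$ matches $i$ with $N+1-i$. The permutations of $\{2,\dots,N-1\}$
have two orbits on $I$, according to whether $1$ is matched with $N$. These
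orbits contain $\sigma$ and $s_1\sigma s_1$. The last assertion follows because
$m_{szs}=m_zT_s^{\pm1}$ whenever $szs\neq z$.
\end{proof}

There remains the pair $(H\times H,H)$, which corresponds to a complex group.
Let $W_H$ be the Weyl group of $H$, acting in its reflection representation of
dimension $\ell$. Here $\cM_0$ is the Hecke algebra of $W_H$ with its standard
basis, and $C_w=\sum_yP_{y,w}T_y$. For an irreducible character $\chi$ of
$W_H$, let $\chi_q$ be the corresponding character of the Hecke algebra. Let
$\{\psi,\chi\}$ denote the entries of Lusztig's Fourier matrix, as
in~\cite{WW}.

\begin{proposition}\label{p:complex}
For the pair $(H\times H,H)$ and $h\in\cM_0$, we have
\[\tau(h)=\frac{(1-q)^\ell}{|W_H|}\sum_{\chi,\psi}\{\psi,\chi\}\,\chi_q(h)
\sum_{w\in W_H}\psi(w)\frac{\det(1+aq\,w)}{\det(1-q\,w)},\]
where $\chi$ and $\psi$ run over the irreducible characters of $W_H$.
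\end{proposition}
\begin{proof}
The module $M_w$ is the indecomposable Soergel bimodule, shifted to begin in
degree $0$, and $\Tor^S(M_w,\bar S)$ is its Hochschild homology. Webster and
Williamson~\cite{WW} proved that the bigraded Hilbert series of this homology
is the value on $C_w$ of Gomi's Markov trace~\cite{Gomi}. That trace is the
right side above without the factor $(1-q)^\ell$; their $q^{1/2}t$ is our $aq$.
Theorem~\ref{t:minimal} supplies the factor.
\end{proof}

We turn to $\phi$. It can be read off from an open subset of $\cB$. Choose a
rational point of $\ft^{-\sigma}$ that is annihilated only by the roots
vanishing on all of $\ft^{-\sigma}$. Conjugating this point and $\sigma$ by an
element of $W$, we obtain $\omega\in I$ and a dominant $\xi\in\ft^{-\omega}$
whose stabilizer in $W$ fixes $\ft^{-\omega}$ pointwise. Let $J_\omega$ be the
ideal of $\ft^\omega$, and let $U$ be the union of the $K$-orbits $Q$ with
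$\ft_Q\subseteq\ft^\omega$.

\begin{lemma}\label{l:open}
The set $U$ is open, and $H_K^*(U,\IC_\gamma)$ is isomorphic to the image of
$M_\gamma$ in its localization at $J_\omega$.
\end{lemma}
\begin{proof}
Let $P\supseteq B$ be the parabolic subgroup defined by $\xi$. For $x\in\cB$,
let $P_x$ be the conjugate of $P$ containing the Borel subgroup $x$. Suppose
that $x\in Q$, and write $\theta_Q=v\omega$ with $v\in W$. Then
$\theta_Q\xi=-v\xi$. So $\theta(P_x)$ is opposite to $P_x$ if and only if
$v\xi=\xi$. By the choice of $\xi$, this says that $\theta_Q=-1$ on
$\ft^{-\omega}$, that is, $x\in U$.

In that case $\mathfrak k+\operatorname{Lie}P_x=\g$, so the $K$-orbit of $P_x$
is open in $G/P$. Some Borel subgroup $x$ containing $T$ has $\theta_Q=\omega$,
so $U$ is not empty. Hence $U$ is the preimage of the open $K$-orbit in $G/P$.

Fix this $x$ and put $L=P_x\cap\theta(P_x)$. The stabilizer $K\cap P_x=K\cap L$
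is reductive of rank $r$. We have
$H_K^*(U,\IC_\gamma)=H^*_{K\cap L}(\cB_L,\mathcal G)$, where $\cB_L$ is the
flag variety of $L$ and $\mathcal G$ is a semisimple complex on it. This is a
direct summand of $H^*_{K'}(\cB_L,\mathcal G)$, where $K'$ is the identity
component of $K\cap L$. As $\cB_L$ is projective, the latter module is free
over $H^*_{K'}(\pt)$ by the decomposition theorem. Both $S$ and $H^*_{K'}(\pt)$
are finite over $H_L^*(\pt)$, and they induce the same action of this ring. It
follows that $H_K^*(U,\IC_\gamma)$ is zero or a Cohen--Macaulay $S$-module of
dimension $r$.

By Lemma~\ref{l:filtration}, this module is supported on $\ft^\omega$. So it
has no associated prime other than $J_\omega$, and it embeds in its
localization. By the same lemma, it is a quotient of $M_\gamma$ by a submodule
supported on the spaces $\ft_Q$ with $Q\not\subseteq U$. None of these spaces
contains $\ft^\omega$, since they have dimension at most $r$. The submodule
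therefore vanishes after localization.
\end{proof}

For the pair $(G,K_0)$, the set $U$ is the single orbit $Q_\omega$. Hence
$\omega$ is the longest element of $I$. For each $z\in I$, choose a chain
$z=z_0,z_1,\dots,z_k=\omega$ with $z_i=s_iz_{i-1}s_i$ and $l(z_i)>l(z_{i-1})$,
and put
\[h_z=(T_{s_1}+1-q)\cdots(T_{s_k}+1-q).\]
Define a $\mathbb Z[q^{\pm1}]$-linear form $\eta$ on $\cM$ by
\begin{equation}\label{e:eta}
\eta(C_\gamma)=\sum_{Q:\ \ft_Q\subseteq\ft^\omega}
(1-q)^{r-\dim\ft_Q}\,q^{d_\gamma-d_Q}P_{Q,\gamma}(q^{-1}).
\end{equation}

\begin{proposition}\label{p:phi}
For all $m\in\cM$, we have $\phi(m)=\sum_{z\in I}\eta(mh_z)\,m_z$.
\end{proposition}
\begin{proof}
For a finitely generated graded $S$-module $M$, consider $(1-q)^r$ times the
Hilbert series of the image of $M$ in $M_{J_\omega}$. This invariant is
additive on direct sums. By Lemmas~\ref{l:open} and~\ref{l:filtration}, its
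value on $M_\gamma$ is $\eta(C_\gamma)$. The same lemmas for $(G,K_0)$ show
that its value on $M_z$ is $1$ for $z=\omega$ and $0$ otherwise. This is the
coefficient of $m_\omega$ in $C_z$. Therefore $\eta(m)$ is the coefficient of
$m_\omega$ in $\phi(m)$, for every $m\in\cM$.

Now let $m'\in\cM_0$. If $l(sys)>l(y)$, then~\eqref{e:action} shows that the
coefficient of $m_{sys}$ in $m'(T_s+1-q)$ equals the coefficient of $m_y$ in
$m'$. So the coefficient of $m_z$ in $\phi(m)$ equals that of $m_\omega$ in
$\phi(m)h_z=\phi(mh_z)$, which is $\eta(mh_z)$.
\end{proof}

Putting these computations together gives our main theorem. By
Section~\ref{s:reduction}, it computes $H^*(\g,K;X\otimes F^*)$ for all
irreducible $X$ and $F$.

\begin{theorem}\label{t:main}
Suppose that the Lie algebra of $G_\R$ has no factor
$\mathfrak{sl}_{2n+1}(\R)$. Then, for every parameter $\gamma$,
\[\sum_n\dim H^n(\g,K;X_\gamma)\,t^n=
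t^{c_\gamma}\sum_{z\in I}\eta(C_\gamma h_z)\,\tau(m_z)
\Big|_{q=t^2,\ a=t^{-1}},\]
where $\eta$ is given by~\eqref{e:eta} and $\tau$ by
Propositions~\ref{p:small}, \ref{p:markov} and~\ref{p:complex}. In particular:
\begin{enumerate}[(i)]
\item If $\rk G=\rk K$, then this polynomial is
$t^{c_\gamma}\eta(C_\gamma)|_{q=t^2}$, and the sum in~\eqref{e:eta} runs over
all orbits.
\item If $G_\R$ is a complex group, so that $\gamma=w\in W_H$, then it is
$t^{c_w}\tau(C_w)|_{q=t^2,\,a=t^{-1}}$, where $\tau$ is the Markov trace of
Proposition~\ref{p:complex}.
\end{enumerate}
\end{theorem}
\begin{proof}
Combine Proposition~\ref{p:tor}, equation~\eqref{e:tauphi} and
Proposition~\ref{p:phi}. In case~(i), $I$ has one element and
$\tau(m_\sigma)=1$. In case~(ii), we may take $K=K_0$, and then $\phi$ is the
identity.
\end{proof}

As a check, take the trivial representation of $SL_4(\R)$. The set $I$ is a
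chain of three elements, with basis vectors $m_\sigma$, $m_\sigma T_1$ and
$m_\sigma T_1T_2$. By Proposition~\ref{p:markov}, the values of $\tau$ on them
are $1+aq$, $aq(q-1)$ and $aq^2(q-1)$, with sum $1+aq^3$. We have
$C_\gamma h_z=C_\gamma$ for all $z$, and the five orbits in $U$ give
\[\eta(C_\gamma)=2q^2+2q(1-q)+(1-q)^2=1+q^2.\]
The theorem yields $(1+t^4)(1+t^5)$, the Poincar\'e polynomial of
$SU(4)/SO(4)$.

For a non-unitary example, take $SL_4(\C)$ and $w=s_2s_1s_3s_2$. Here $c_w=2$
and $C_w=(T_2+1)(T_1+1)(T_3+1)(T_2+1)$, whose Markov trace is
$(1+q)(1+aq^2)^3$. The cohomology has Poincar\'e polynomial
$t^2(1+t^2)(1+t^3)^3$. Its total dimension is $16=2^3P_{1,w}(1)$, in agreement
with Corollary~\ref{c:total}.

Condition~\eqref{e:star} cannot be removed from Theorem~\ref{t:minimal} or
Corollary~\ref{c:total}. For $SL_3(\R)$, consider the rank one local system
with monodromy $-1$ on the complement of the $SO_3$-invariant conic in
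$\mathbb P^2$. Extend it by zero and pull it back to $\cB$. The result is a
complex $\IC_\gamma$ that vanishes on the closed orbit. It restricts to the
trivial local system on exactly one orbit $Q$, which has codimension one. By
Lemma~\ref{l:filtration}, $M_\gamma=\C[\ft_Q]\langle1\rangle$ with $\ft_Q$ a
line. So $X_\gamma$ has one-dimensional cohomology in each of the degrees $2$
and $3$, although the sum in Corollary~\ref{c:total} is zero.

For $SL_{2n+1}(\R)$, Corollary~\ref{c:block} still decides when the cohomology
vanishes, and Proposition~\ref{p:tor} reduces its computation to resolving a
direct summand of one of the explicit modules given by~\eqref{e:BS}. We do not
know a formula for it in terms of Kazhdan--Lusztig--Vogan polynomials.

\end{document}
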